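\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}

\title{Preserving all Non-Trivial Min-Cuts with Stars and Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lo, Schmidt and Thorup proved that a simple graph with $n$ vertices, $m$ edges and minimum degree $\delta$ can be contracted, deterministically and in near-linear time, to $O(n/\delta)$ vertices and $O(n)$ edges without losing a non-trivial min-cut. Their proof rests on the cactus theorem and on the edge-connectivity algorithm of Kawarabayashi and Thorup.

We give a short proof that needs neither. It consists of a greedy choice of stars and a few counting arguments, and its only outside ingredient is the sparse certificate of Nagamochi and Ibaraki. It uses no flows, diffusions, expander decompositions or randomness. The running time is $O(m+n\delta\log\delta)$, which also gives a deterministic $O(m\log n)$ time algorithm for edge-connectivity.
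\end{abstract}

\section{Introduction}
A cut is \emph{trivial} if one of its sides is a single vertex. The sizes of the trivial cuts are the vertex degrees, so a min-cut algorithm may contract any vertex sets that no non-trivial min-cut splits. In simple graphs, such contractions reduce the number of vertices by a factor of order $\delta$. In this paper, we show that they can be found deterministically by elementary means.

\subsection{Previous Work}
Kawarabayashi and Thorup~\cite{KT} contract a simple graph to $\tilde O(n/\delta)$ vertices and $\tilde O(n)$ edges in deterministic time $\tilde O(m)$, where $\tilde O$ suppresses logarithmic factors. They repeatedly find low-conductance cuts with PageRank. Henzinger, Rao and Wang~\cite{HRW} use local flows instead, and compute the edge-connectivity in time $O(m\log^2 n\,(\log\log n)^2)$.

The optimal sizes $O(n/\delta)$ and $O(n)$ are the main result of Lo, Schmidt and Thorup~\cite{LST}. They run the algorithm of~\cite{KT} to obtain the cactus of all min-cuts~\cite{DKL}, reduce it by local rules, and bound what remains by a structural analysis.

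There are simpler arguments for weaker statements. Rubinstein, Schramm and Weinberg~\cite{RSW} give a short proof that only $O(n)$ edges lie in non-trivial min-cuts, but no near-linear algorithm that finds these edges. Ghaffari, Nowicki and Thorup~\cite{GNT} reach the optimal sizes with a Monte Carlo algorithm based on random 2-out contractions (see also~\cite{CC}), and Apers et al.~\cite{Star} contract random stars. The deterministic algorithm of Saranurak~\cite{Sar} and its simplification by El-Hayek, Henzinger and Zheng~\cite{EHZ} call an expander decomposition and lose factors $n^{o(1)}$ in size and time. In August 2026, the authors of~\cite{EHZ} reported that no simplification of~\cite{KT} with near-linear running time was known.

\subsection{Our Results}
We give a direct proof of the main theorem of~\cite{LST} (Theorem~2 there), with a better time bound. Throughout, $G$ is a simple graph with $n$ vertices, $m$ edges and minimum degree $\delta\ge1$.

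\begin{theorem}\label{thm:main}
A deterministic algorithm finds, in time $O(m+n\delta\log\delta)\subseteq O(m\log n)$, a partition of $V(G)$ whose contraction leaves $O(n/\delta)$ vertices and $O(n)$ edges and preserves every non-trivial min-cut of $G$.
\end{theorem}

The proof is in Section~\ref{sec:sparsify}. It replaces both the algorithm of~\cite{KT} and the cactus analysis of~\cite{LST}. The one result it cites, Lemma~\ref{lem:NI}, is already a subroutine of~\cite{KT}. In Section~\ref{sec:applications} we deduce the compact cactus theorem of~\cite{LST} (Theorem~1 there) and improve the time bound of~\cite{HRW}.

\begin{theorem}\label{thm:cactus}
From a cactus representation for all min-cuts of $G$, one can compute in linear time a cactus representation with $O(n/\delta)$ nodes for the non-trivial min-cuts of $G$.
\end{theorem}

\begin{corollary}\label{cor:connectivity}
A min-cut of $G$ can be found deterministically in time $O(m+n\delta\log n)$.
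\end{corollary}

We have not optimized the constants, and they are much larger than the constant $30$ mentioned in~\cite{LST}.

\subsection{Technical Overview}
In a graph on $h$ vertices, a sparse certificate covers all cuts of size at most $t$ with $th$ edges. We make $h$ small by sending each vertex to a neighbor among $O(n/\delta)$ star centers. This may send some vertices across a min-cut. But a min-cut has at most $\delta$ edges, so if we choose $k$ systems of stars and never send a vertex to the same neighbor twice, most systems misplace only $O(\delta/k)$ vertices.

When all degrees are $O(\delta)$, such a system inflates the cut to size $O(\delta^2/k)$, and a certificate with $O(n\delta/k)$ edges covers the inflated cut. Each misplaced vertex meets many edges of this certificate, so we recover the original cut by adding all edges at vertices of high certificate degree. A majority vote removes the need to know which systems were good. For $k$ of order $\delta$, only $O(n)$ edges remain. We reach this value by doubling $k$, each time processing only the edges that survived the previous vote.

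Several ingredients are borrowed. Star contraction is from~\cite{Star}, and the use of dominating sets for edge-connectivity goes back to Matula~\cite{Mat}. Taking certificates of contracted graphs and voting on the edges is from~\cite{GNT}. The recovery step is a form of the shaving in~\cite{KT}; see also~\cite{RSW,EHZ}. What is new, to our knowledge, is to let the stars damage the cut and to repair it afterwards, so that averaging over greedy choices can replace randomness.

\section{Preliminaries}
A \emph{cut} of a multigraph is a non-empty proper subset $X$ of its vertices, and its \emph{sides} are $X$ and the complement of $X$. We write $\partial X$ for the set of edges between the sides and call $|\partial X|$ the \emph{size} of $X$. A \emph{min-cut} is a cut of least size. The size of the min-cuts of $G$ is denoted by $\lambda$, so $\lambda\le\delta$. To \emph{contract} a partition of the vertices, we merge each part into one vertex, dropping loops and keeping parallel edges. A cut is \emph{preserved} if it is a union of parts.

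\begin{lemma}[Nagamochi and Ibaraki~\cite{NI}]\label{lem:NI}
Given a multigraph with $h$ vertices and $q$ edges and an integer $t\ge1$, one can find deterministically in time $O(h+q)$ a set $S$ of at most $th$ edges such that $|S\cap\partial X|\ge\min\{t,|\partial X|\}$ for every cut $X$.
\end{lemma}

We call $S$ a \emph{$t$-certificate}. It contains $\partial X$ whenever $|\partial X|\le t$. One obtains it by removing a maximal spanning forest $t$ times and collecting the removed edges; the algorithm of~\cite{NI} does this in a single graph search.

\section{Contraction-Based Sparsification}\label{sec:sparsify}
Adapting a term from~\cite{AKT}, we call a cut \emph{friendly} if it has size at most $\delta$ and every vertex has at least $\delta/2$ neighbors on its own side. We first pass to a nearly regular graph in which the non-trivial min-cuts are friendly. No other property of min-cuts will be used.

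\begin{lemma}\label{lem:regular}
In time $O(m)$ one can construct a simple graph $J$ with $N\le2n$ vertices and all degrees in $[\delta,4\delta]$, whose edges are identified with distinct edges of $G$, such that the edge set of every non-trivial min-cut of $G$ is the edge set of a friendly cut of $J$.
\end{lemma}
\begin{proof}
Let $G_0$ be the spanning subgraph of $G$ formed by a $\delta$-certificate. Its degrees are at least $\delta$ and its cuts have size at least $\lambda$. A non-trivial min-cut $X$ of $G$ keeps all its $\lambda$ edges in $G_0$. Moving one vertex to the other side of $X$ gives a cut again, which cannot be smaller. Hence every vertex has at least half of its $G_0$-neighbors on its own side, and $X$ is friendly in $G_0$.

To obtain $J$, split each vertex of degree more than $4\delta$ into copies, and distribute its edges so that every copy gets between $2\delta$ and $4\delta$ of them. Put each copy on the side of its original. At most $\delta$ of its edges cross the cut, so the cut stays friendly. Finally, $\delta N\le2|E(G_0)|\le2\delta n$.
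\end{proof}

Fix this graph $J$, and let $\eps:=10^{-4}$. The next lemma chooses the stars.

\begin{lemma}\label{lem:stars}
Given $L\subseteq V(J)$ and a positive integer $k\le\delta/2$, one can compute in time $O(k(N+\delta|L|))$ partial maps $p_1,\dots,p_k$ from $V(J)$ to $V(J)$ that fix every vertex outside $L$ and satisfy the following.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For each $v\in L$, those of $p_1(v),\dots,p_k(v)$ that are defined are distinct neighbors of $v$.
\item The image of each $p_i$ contains at most $N/(\eps\delta)$ vertices of $L$.
\item Each $p_i$ is undefined on at most $2\eps|L|$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
We build the maps in turn. While building $p_i$, call $v\in L$ \emph{available} to a neighbor $w$ if $p_i(v)$ is still undefined and no earlier map sends $v$ to $w$. Visit every vertex $w$ once. If $w\notin L$, or if at least $\eps\delta$ vertices are available to $w$, set $p_i(v):=w$ for all $v$ available to $w$. Otherwise skip $w$. This ensures (i) and (ii).

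Let $U$ be the set on which $p_i$ stays undefined. Each $v\in U$ was available to at least $\delta-k\ge\delta/2$ neighbors when they were visited, and all of these were skipped. A skipped vertex lies in $L$ and had fewer than $\eps\delta$ available vertices. Thus $|U|\delta/2\le\eps\delta|L|$, which is (iii).

For the time bound, let each vertex keep a list of its neighbors in $L$ that have never been sent to it. These lists have total length at most $4\delta|L|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
A \emph{cover} is a set $F\subseteq E(J)$ that contains $\partial X$ for every friendly cut $X$ of $J$. We shrink covers with the following lemma, which is proved in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
Given a cover $F$ and an integer $k$ with $32\le k\le\delta/2$, one can compute in time $O(N\delta+k|F|)$ a cover $F'$ with $|F'|\le|F|/4+cN\delta/k$, where $c$ is an absolute constant.
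\end{lemma}

We may take $c\ge16$. Start with the cover $F_{16}:=E(J)$, which has at most $2N\delta$ edges. For $k=32,64,\dots$, as long as $k\le\delta/2$, obtain $F_k$ from $F_{k/2}$ by Lemma~\ref{lem:key}. By induction,
\[
|F_k|\le 2cN\delta/k .
\]
Hence each of the at most $\log_2\delta$ rounds takes time $O(N\delta)=O(n\delta)$. The index of the last cover $F$ exceeds $\delta/4$, so $|F|\le8cN=O(n)$.

Now regard $F$ as a set of edges of $G$ and contract the components of $G-F$. Only edges of $F$ survive. By Lemma~\ref{lem:regular}, every non-trivial min-cut has all its edges in $F$ and is therefore preserved. At most $n/\delta$ components have more than $\delta$ vertices. Since $G$ is simple, a component with $s\le\delta$ vertices is left by at least $s(\delta+1-s)\ge\delta$ edges, all of them in $F$. So there are at most $n/\delta+2|F|/\delta=O(n/\delta)$ components. \qed

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}
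Call the components of $J-F$ \emph{pieces}, and let $L$ be the set of vertices whose piece has at most $\delta/8$ vertices. Every vertex of $L$ meets at least $7\delta/8$ edges of $F$, so $\delta|L|\le3|F|$. Take the maps $p_1,\dots,p_k$ of Lemma~\ref{lem:stars}, set $t:=\lfloor17\delta^2/k\rfloor$, and do the following for each $i$.
\begin{enumerate}
\item Form a multigraph $H_i$ on the pieces that meet the image of $p_i$. Each edge $uv\in F$ for which $p_i(u)$ and $p_i(v)$ are defined becomes an edge between the pieces of $p_i(u)$ and $p_i(v)$. Edges keep their identity, and loops are dropped.
\item Let $S_i\subseteq F$ consist of a $t$-certificate of $H_i$ and all edges of $F$ with an end on which $p_i$ is undefined.
\item Call a vertex of $J$ \emph{heavy} if it meets at least $\delta/4$ edges of $S_i$. Let $T_i$ consist of $S_i$ and all edges of $F$ with a heavy end.
\end{enumerate}
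Let $F'$ be the set of edges that belong to at least $k/2$ of the sets $T_i$. Finding the pieces takes time $O(N\delta)$, and each index $i$ takes time $O(N+|F|)$, which gives the stated time bound.

\paragraph{The size of $F'$.}
At most $8N/\delta$ pieces lie outside $L$, so $H_i$ has $O(N/\delta)$ vertices by~(ii), and its certificate has $O(N\delta/k)$ edges. By~(iii), $S_i$ has at most $4\delta\cdot2\eps|L|\le24\eps|F|$ further edges. There are at most $8|S_i|/\delta$ heavy vertices, so $|T_i|\le33|S_i|$. Therefore
\[
|F'|\le\frac2k\sum_{i=1}^k|T_i|\le66\cdot24\,\eps|F|+O(N\delta/k)\le|F|/4+O(N\delta/k).
\]

\paragraph{$F'$ is a cover.}
Fix a friendly cut $X$. Let $M_i\subseteq L$ be the set of vertices that $p_i$ sends to the opposite side of $X$. By~(i), each edge of $\partial X$ is used in this way at most once in each direction, so $\sum_i|M_i|\le2\delta$. Hence at least $k/2$ indices $i$ satisfy
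\[
|M_i|\le4\delta/k\le\delta/8 .
\]
It suffices to show that $\partial X\subseteq T_i$ for each such $i$.

Since $F$ is a cover, every piece lies on one side of $X$, so $X$ divides the vertices of $H_i$ into two classes. An edge of $H_i$ joins the two classes only if, as an edge of $J$, it lies in $\partial X$ or has an end in $M_i$. There are at most $\delta+4\delta|M_i|\le17\delta^2/k$ such edges, so the certificate contains every edge between the classes. Consequently,
\begin{equation}\label{eq:side}
\text{if } uv\in F\setminus S_i, \text{ then $p_i(u)$ and $p_i(v)$ are defined and on the same side of $X$.}
\end{equation}

We claim that every $v\in M_i$ is heavy. It has at least $\delta/2$ neighbors on its own side. At most $\delta/8$ of them lie in its piece, because $v\in L$, and at most $\delta/8$ lie in $M_i$. Let $w$ be any of the at least $\delta/4$ others. Then $vw\in F$, and $p_i(w)$ is either undefined or on the side of $v$, whereas $p_i(v)$ is on the opposite side. So $vw\in S_i$ by~\eqref{eq:side}, which proves the claim.

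Finally, let $uv\in\partial X\subseteq F$. If $u$ or $v$ lies in $M_i$, then $uv$ has a heavy end. Otherwise $uv\in S_i$ by~\eqref{eq:side}. In both cases $uv\in T_i$. \qed

\subsection{Tightness}
The example of~\cite{LST} shows that neither size bound can be improved. For $\delta\ge4$, arrange $r\ge3$ copies of $K_{\delta+1}$ in a ring and join consecutive copies by matchings of size $\lfloor\delta/4\rfloor$. Splitting a clique costs at least $\delta$ edges, so each clique is a non-trivial min-cut. Preserving these cuts requires $r=n/(\delta+1)$ vertices and $r\lfloor\delta/4\rfloor=\Omega(n)$ edges.

\section{Finding and Representing Min-Cuts}\label{sec:applications}

\subsection{Proof of Corollary~\ref{cor:connectivity}}
We finish as in~\cite{KT}. Given a connected multigraph with $q\ge2$ edges and an integer $t\ge1$, Gabow's deterministic algorithm~\cite{Gab} finds a min-cut or reports that all cuts have size at least $t$, in time $O(tq\log q)$. We may assume that $G$ is connected. With $t=\delta$, we can thus decide in time $O(n\delta\log n)$ whether the contracted graph of Theorem~\ref{thm:main} has a cut of size less than $\delta$, and if so find a smallest one. Such a cut is a min-cut of $G$. If there is none, then $\lambda=\delta$ and we return a vertex of minimum degree. \qed

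\subsection{Proof of Theorem~\ref{thm:cactus}}
A \emph{cactus} is a connected loopless multigraph in which each edge lies on exactly one cycle, where two parallel edges count as a cycle. We call its vertices \emph{nodes}. Its min-cuts arise by deleting two edges of one cycle. A \emph{cactus representation} for a family $\mathcal S$ of min-cuts of $G$ is a cactus $\mathcal K$ with a map $\varphi\colon V(G)\to V(\mathcal K)$ such that the preimage of every min-cut of $\mathcal K$ is a min-cut of $G$, and every member of $\mathcal S$ is such a preimage. A node is \emph{empty} if its preimage is empty.

Deleting all edges of a cycle leaves one component for each of its nodes, which we call a \emph{branch}. Every branch is a min-cut of $\mathcal K$ and so has a non-empty preimage. Hence cutting a cycle into two arcs of at least two nodes each represents a non-trivial cut. We modify the given representation in two steps; the second is Modification~(iii) of~\cite{LST}.
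\begin{enumerate}
\item Call an edge of $\mathcal K$ \emph{useful} if it crosses a min-cut of $\mathcal K$ with a non-trivial preimage. Contract all other edges.
\item While some empty node lies on exactly two cycles, one of which has length two, contract that cycle of length two.
\end{enumerate}
Contracting edges of a cactus gives a cactus whose min-cuts are the old ones that avoid these edges. So Step~1 keeps all non-trivial min-cuts. In Step~2, the cut of the contracted cycle is still represented by the other cycle.

Step~1 only has to test cycles of length at most three. This requires the sizes of the preimages of their branches, which one depth-first search provides. In Step~2, the merged node qualifies only if the other node of the contracted cycle did, so one pass suffices. The total time is linear.

After Step~1, any two nodes lie in different branches of some cycle. If this cycle has length at least four, two arcs as above separate the two branches. Otherwise a useful edge of the cycle joins them. In both cases a min-cut with a non-trivial preimage separates the two nodes. By Theorem~\ref{thm:main}, the number $a$ of non-empty nodes is therefore $O(n/\delta)$, and Step~2 does not change it.

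To count the empty nodes after Step~2, we may assume that a cycle remains. Consider the tree that joins each cycle to its nodes (the xylem of~\cite{LST}). Each leaf is a node that forms a branch by itself and is thus non-empty. In a tree with at most $a$ leaves, at most $3a$ edges meet a vertex of degree at least three. By Step~2, every empty node is an end of such an edge, and no edge of the tree joins two nodes. So the cactus has at most $4a=O(n/\delta)$ nodes. \qed

\end{document}
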